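\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,amsfonts,hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ve}{\varepsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[LOCAL RIGIDITY OF ACTIONS ON TORI]{LOCAL RIGIDITY OF PARTIALLY HYPERBOLIC ACTIONS ON TORI IN THE $C^1$ TOPOLOGY}
\author{Claude}
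\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $\ZZ^k$ actions by toral automorphisms without rank one factors. In the first part of the paper we prove that every smooth action which is $C^1$-close to such an action is smoothly conjugate to it. The neutral space may have any dimension and Jordan blocks are allowed. Previously this was known for perturbations that are small together with many derivatives. We also prove centralizer rigidity for all irreducible ergodic non-hyperbolic toral automorphisms. These systems are not accessible. The place of accessibility is taken by a quantitative density theorem for paths along stable and unstable leaves, which is proved in the second part by means of a Koszul complex.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we carry the geometric approach to local rigidity from accessible to non-accessible partially hyperbolic actions. The outcome is differentiable rigidity under $C^1$-small perturbations for every higher rank action by toral automorphisms.

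A. Katok and R. Spatzier \cite{KS} proved that the standard Anosov actions of higher rank abelian groups are rigid under $C^1$-small perturbations. For higher rank $\ZZ^k$ actions on tori with an Anosov element, F. Rodriguez Hertz and Zhiren Wang \cite{RHW} showed that no closeness is needed at all. Both proofs start from a continuous conjugacy or orbit equivalence supplied by hyperbolic theory. A partially hyperbolic action offers no such starting point, and D. Damjanovi\'c and A. Katok introduced two ways around this difficulty.

The first is a KAM iteration. In \cite{DK1} it gives local rigidity for all higher rank actions by toral automorphisms, provided that the perturbation is small in the $C^l$ topology, where $l$ is large and depends on the action.

The second is the geometric method of \cite{DK2}, which builds the conjugacy along broken paths in leaves of Lyapunov foliations. It was extended to non-split groups by Zhenqi Wang \cite{W}, and to a wide class of symmetric and twisted symmetric space examples by K. Vinhage and Zhenqi Wang \cite{VW}, where $C^1$-closeness suffices. As is pointed out in \cite[Section 2.4]{W} and in \cite[Section 4]{VW}, the method needs the contracting distributions and their brackets to span the tangent space. On a torus these distributions commute, so the condition fails whenever there is a neutral direction.

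To our knowledge, the results on tori that point towards the $C^1$ topology all concern a two-dimensional center. F. Rodriguez Hertz \cite{RH} proved density of invariant $su$-saturated sets for volume preserving perturbations of irreducible automorphisms with such a center; see \cite{AU} for the reducible case. Building on \cite{RH}, S. Sandfeldt \cite{S} proved that a volume preserving $C^1$-small perturbation is smoothly conjugate to the automorphism if its centralizer has maximal rank, under a further condition on the eigenvalues.

Our purpose is to prove $C^1$ local rigidity on tori with no restriction on the center, on the eigenvalues or on invariant volumes. The proof does not use the KAM theorem of \cite{DK1}, and so reproves it. It has three main points:
\begin{itemize}
\item[(i)] for any $C^1$-small perturbation, the ends of $su$-paths with boundedly many legs of length at most $R$ are $R^{-\delta}$-dense;
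\item[(ii)] in higher rank, (i) forces the group of $su$-holonomies to be a two-step nilpotent Lie group;
\item[(iii)] averages over this group converge to the missing central component of the conjugacy, because the gain $R^{-\delta}$ beats the distortion of long holonomies.
\end{itemize}

In Section \ref{sec:paths} we state (i) as Theorem \ref{th:dense} and carry out (iii). In Section \ref{sec:proofs} we establish (ii) and prove the main results. Section \ref{sec:koszul} is the algebraic part of the paper and contains the proof of Theorem \ref{th:dense}.

Several ideas come from earlier work. The parametrization of stable and unstable leaves by the map of Franks \cite{F} is used in \cite{S}, and so is the plan of proving centralizer rigidity by finding an Anosov element. The Gleason--Palais theorem is applied to groups of Lyapunov paths in \cite{SV}. The principle that homogeneity under holonomies implies smoothness appears in \cite{Wi}. For background on partial hyperbolicity see \cite{HPS,PSW}.

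\section{Setting and results}

\subsection{Higher rank actions by toral automorphisms}
Let $\TT^d=\RR^d/\ZZ^d$. A matrix in $\GL(d,\ZZ)$ is \emph{ergodic} if no eigenvalue is a root of unity. It is \emph{hyperbolic} if no eigenvalue has modulus one, and \emph{irreducible} if its characteristic polynomial is irreducible over $\QQ$. The \emph{linear part} of a $\ZZ^k$ action on $\TT^d$ is the induced action on $\pi_1(\TT^d)=\ZZ^d$.

\begin{definition}
A homomorphism $\rho:\ZZ^k\to\GL(d,\ZZ)$ is of \emph{higher rank} if there is a subgroup $\Sigma\cong\ZZ^2$ of $\ZZ^k$ such that $\rho(a)$ is ergodic for every $a\in\Sigma\setminus\{0\}$.
\end{definition}

This is the hypothesis of \cite{DK1}. It is equivalent to the absence of rank one factors \cite{St}.

The logarithms of the moduli of the joint eigenvalues of $\rho$ extend to linear functionals $\chi$ on $\RR^k$, the \emph{Lyapunov exponents}. They give an invariant splitting $\RR^d=\bigoplus_\chi E_\chi$. The \emph{neutral space} $E_0$ is non-trivial exactly when no $\rho(a)$ is hyperbolic. The components of the complement of the hyperplanes $\ker\chi$, $\chi\ne0$, are the \emph{Weyl chambers}.

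\subsection{Centralizers}
For a $C^\infty$ diffeomorphism $f$, let $Z^\infty(f)$ be the group of $C^\infty$ diffeomorphisms that commute with $f$. Suppose that $A\in\GL(d,\ZZ)$ is irreducible, with $r_1$ real eigenvalues and $r_2$ pairs of non-real ones. Its centralizer $Z(A)$ in $\GL(d,\ZZ)$ is the unit group of an order in the field $\QQ(A)$, and so has rank $r_1+r_2-1$. The centralizer rigidity problem of Damjanovi\'c, Wilkinson and Xu \cite{DWX} asks whether a perturbation that retains so large a centralizer must be algebraic.

\subsection{Formulation of results}

\begin{theorem}[Differentiable rigidity in the $C^1$ topology]\label{th:1}
Let $\rho:\ZZ^k\to\GL(d,\ZZ)$ be of higher rank. If $\alpha$ is a $C^\infty$ action of $\ZZ^k$ on $\TT^d$ whose generators are sufficiently $C^1$-close to those of $\rho$, then there is a $C^\infty$ diffeomorphism $h$ of $\TT^d$ such that $h\circ\alpha(a)=\rho(a)\circ h$ for all $a\in\ZZ^k$.
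\end{theorem}

If the linear part contains a hyperbolic matrix, it is enough that a single element be close to its linear part. That element need not be the hyperbolic one, and the neighborhood does not depend on the rest of the action.

\begin{theorem}[Rigidity from one element]\label{th:2}
Every ergodic $A\in\GL(d,\ZZ)$ has a $C^1$ neighborhood $\mathcal U$ with the following property. Let $\alpha$ be a $C^\infty$ action of $\ZZ^k$ on $\TT^d$ whose linear part is of higher rank and contains a hyperbolic matrix. If some element of $\alpha$ lies in $\mathcal U$, then $\alpha$ is $C^\infty$ conjugate to an affine action.
\end{theorem}

\begin{corollary}[Centralizer rigidity]\label{cor:1}
Let $A\in\GL(d,\ZZ)$ be irreducible, ergodic and not hyperbolic. Let $f$ be a $C^\infty$ diffeomorphism sufficiently $C^1$-close to $A$. Then $Z^\infty(f)$ has a finite index subgroup isomorphic to $\ZZ^\ell$ with $\ell\le r_1+r_2-1$. Equality holds if and only if $f$ is $C^\infty$ conjugate to $A$.
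\end{corollary}

\subsection{Comments on related problems}
Corollary \ref{cor:1} was proved in \cite{S} under three further assumptions: the center is two-dimensional, no three eigenvalues have the same modulus, and $f$ preserves volume. The stronger dichotomy suggested there, that either $\ell=1$ or $f$ is smoothly conjugate to $A$, is not proved here. It would follow if the hyperbolic matrix could be dropped from Theorem \ref{th:2}. The first difficulty is to bound the central derivatives of elements that are far from linear.

We also do not treat automorphisms of nilmanifolds. There the neutral subgroup need not commute with the stable one, and the holonomies have no parametrization as simple as the one used below.

\section{First integrals of the stable and unstable foliations}\label{sec:paths}

This section concerns a single diffeomorphism. It will be applied both to regular elements of an action and to elements close to a wall of a Weyl chamber. For this reason we allow weak expansion and contraction in the center.

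\subsection{Preliminaries}\label{sec:prelim}
A subspace $V\subset\RR^d$ is \emph{Diophantine} with exponent $\kappa\ge1$ if there is a constant $C$ such that for every $N\geq1$ there are linearly independent $n_1,\dots,n_d\in\ZZ^d$ with
\begin{equation}\label{eq:dioph}
\abs{n_i}\le CN^\kappa,\qquad \dist(n_i,V)\le C/N .
\end{equation}

\begin{lemma}\label{le:dioph}
If $V$ is spanned by vectors with algebraic coordinates and lies in no proper rational subspace, then $V$ is Diophantine.
\end{lemma}

\begin{proof}
Write $\xi_V$ for the orthogonal projection of $\xi$ to $V$. For $\xi\in\ZZ^d\setminus\{0\}$ we have $\xi_V\neq0$, so Liouville's inequality gives $\abs{\xi_V}\ge c\abs\xi^{-\kappa}$ for some $c>0$ and $\kappa\geq1$. For $T\ge1$ let
$$K=\{y:\abs{y_V}\le T,\ \dist(y,V)\le1/N\},$$
and let $K^\circ$ be the polar body. A vector $\xi\in d!\,K^\circ$ satisfies $\abs{\xi_V}\le d!/T$ and $\abs\xi\le2\,d!\,N$. If $T=CN^\kappa$ with $C$ large, no non-zero integer vector does this. Mahler's inequality for successive minima, $\lambda_d(K)\lambda_1(K^\circ)\le d!$ (see \cite[Chapter VIII]{C}), now shows that $K$ contains $d$ independent integer vectors.
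\end{proof}

Let $A\in\GL(d,\ZZ)$ preserve a splitting $\RR^d=E^s\oplus E^c\oplus E^u$, and assume that $V=E^s\oplus E^u$ is Diophantine with exponent $\kappa$. Denote the projections by $\pi^s,\pi^c,\pi^u$, and put $\pi_V=\pi^s+\pi^u$. We say that $A$ is \emph{$\ve$-neutral} if, for some $\lambda>0$ and $\Lambda>1$, the logarithms of the moduli of its eigenvalues on $E^s$, $E^c$, $E^u$ lie respectively in
$$(-\Lambda\lambda,-\lambda),\qquad(-\ve\lambda,\ve\lambda),\qquad(\lambda,\Lambda\lambda).$$
We use a Euclidean norm in which the splitting is orthogonal and the same bounds hold for the expansion of vectors.

\smallskip
\noindent\emph{Standing assumptions.} We fix an integer $r\ge2$. The matrix $A$ is $\ve$-neutral, with $\ve$ small in terms of $d$, $\kappa$ and $r$ only. The $C^\infty$ diffeomorphism $f$ of $\TT^d$ is $C^1$-close to $A$, in terms of all the preceding data, and $F$ is its lift close to $A$. Constants $C$ may depend on everything, including $f$. The constants implied in exponents $O(\ve)$ depend only on $d$, $\kappa$ and $r$. \emph{Periodic} means $\ZZ^d$-periodic.
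\smallskip

We use the following standard facts; see \cite{HPS}, \cite{PSW} and \cite[Section 2]{RH}.
\begin{itemize}
\item[(F1)] There are foliations $W^s,W^c,W^u,W^{cs},W^{cu}$ of $\RR^d$, invariant under $F$ and $\ZZ^d$. Their leaves are graphs over the corresponding linear subspaces, with slopes that tend to zero as $f\to A$. The leaves of $W^c$ are the intersections of leaves of $W^{cs}$ and $W^{cu}$. Also $W^s$ subfoliates $W^{cs}$, and $W^u$ subfoliates $W^{cu}$. Each leaf of $W^s$ meets each leaf of $W^{cu}$ exactly once, and likewise for $W^u$ and $W^{cs}$.
\item[(F2)] In the coordinates given by these graphs, $F$ contracts $W^s$ and $F^{-1}$ contracts $W^u$ by a factor at most $e^{-\lambda}$, and $F^{\pm1}$ are $e^{\ve\lambda}$-Lipschitz along $W^c$. We have $y\in W^{cs}(x)$ if and only if $\abs{F^nx-F^ny}=O(e^{2\ve\lambda n})$ as $n\to+\infty$. We have $y\in W^s(x)$ if and only if this distance is $O(e^{-2\ve\lambda n})$. The same holds for $W^{cu}$ and $W^u$ with $F^{-1}$.
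\item[(F3)] The leaves of all five foliations are uniformly $C^{r+1}$. Inside the leaves of $W^{cs}$ the foliation $W^s$ is uniformly $C^{r+1}$, and so is $W^u$ inside the leaves of $W^{cu}$.
\end{itemize}
Fact (F3) follows from normal hyperbolicity and the $C^r$ section theorem, because $\ve$ is small in terms of $r$. We always use $\pi^c$ as the coordinate on a center leaf.

\subsection{Paths and holonomies}\label{sec:hol}
Since $F-A$ is periodic, the limits
$$H^u=\lim_{n\to\infty}A^{-n}\pi^uF^n,\qquad H^s=\lim_{n\to\infty}A^{n}\pi^sF^{-n}$$
exist. The \emph{Franks map} $H=H^s+H^u:\RR^d\to V$ is continuous and satisfies $HF=AH$, and $H-\pi_V$ is periodic. It is the only such map, because $A$ is hyperbolic on $V$.

By (F2), $H^u$ is constant on leaves of $W^{cs}$. On a leaf of $W^u$ it is injective, since $\abs{\pi^u(F^nx-F^ny)}\to\infty$ for distinct points $x,y$ of the leaf. It maps this leaf onto $E^u$, since it stays at bounded distance from $\pi^u$. The symmetric statements hold for $H^s$. Hence the fibers of $H$ are the center leaves, and $(H,\pi^c)$ is a homeomorphism from $\RR^d$ to $V\times E^c$.

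For $v\in E^s$ let $\tau_vx$ be the unique point of $W^s(x)$ with
$$H(\tau_vx)=H(x)+v.$$
For $v\in E^u$ define $\tau_v$ in the same way using $W^u$. This gives continuous actions of $E^s$ and of $E^u$ on $\RR^d$, which commute with $\ZZ^d$. On a center leaf, $\tau_v$ is the stable or unstable holonomy to another center leaf. The \emph{$su$-group} $\cG$ is the group generated by all the $\tau_v$. We write $\cG(m,R)$ for the set of products of at most $m$ maps $\tau_v$ with $\abs v\le R$.

Suppose that $F'$ is a lift of a diffeomorphism with linear part $B$, and that $F'$ commutes with $F$. Then $B$ commutes with $A$ and preserves the splitting. By (F2), $F'$ preserves the five foliations, and by uniqueness $B^{-1}HF'=H$. Therefore
\begin{equation}\label{eq:equiv}
HF'=BH,\qquad F'\tau_v=\tau_{Bv}F'.
\end{equation}

\begin{lemma}\label{le:hol}
Let $R\ge2$, and let $v\in E^s\cup E^u$ with $\abs v\le R$.
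\begin{itemize}
\item[(a)] $\abs{\tau_vx-x-v}\le CR^{O(\ve)}$ for all $x$.
\item[(b)] On every center leaf, the derivatives of $\tau_v$ of orders $1,\dots,r+1$ are bounded by $CR^{O(\ve)}$.
\item[(c)] If $\abs v\le1$, then $\abs{\tau_vx-x}\le C\abs v^{1/\Lambda}$ for all $x$.
\item[(d)] If $\abs{x-y}\le1$, there is $g\in\cG(2,C)$ with $gx\in W^c(y)$ and $\abs{gx-y}\le C\abs{x-y}$.
\end{itemize}
\end{lemma}

\begin{proof}
We may take $v\in E^s$. For $\abs v\le1$ the points $x$ and $\tau_vx$ are at bounded distance, and (b) follows from (F3). In general put $n=\lceil\lambda^{-1}\log R\rceil$. Then $\abs{A^nv}\le1$ and $\tau_v=F^{-n}\tau_{A^nv}F^n$.

On center leaves, $F^{\pm1}$ are $e^{\ve\lambda}$-Lipschitz and have bounded derivatives up to order $r+1$. By the chain rule, the corresponding derivatives of $F^{\pm n}$ are at most $Ce^{O(\ve)\lambda n}$. This gives (b).

The $V$-component of $\tau_vx-x-v$ is bounded, because $H-\pi_V$ is. Put $d_j=\abs{\pi^c(F^j\tau_vx-F^jx)}$. Then $d_n\le C$, and $d_{j-1}\le e^{\ve\lambda}d_j+C$ because $F^{-1}-A^{-1}$ is bounded. Hence $d_0\le Ce^{\ve\lambda n}$, which gives (a).

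For (c), take $j=\lfloor(\Lambda\lambda)^{-1}\log(1/\abs v)\rfloor$. Then $\abs{A^{-j}v}\le1$, so $F^{-j}x$ and $F^{-j}\tau_vx$ are at bounded distance in one stable leaf. Thus $\abs{\tau_vx-x}\le Ce^{-\lambda j}$.

For (d), go from $x$ along $W^s$ to $W^{cu}(y)$, and then along $W^u$ to $W^{cs}(y)$. By (F1) both legs have length at most $C\abs{x-y}$.
\end{proof}

\subsection{Effective transitivity}
The next theorem is our replacement for local transitivity. It is proved in Section \ref{sec:koszul}, using only Lemma \ref{le:hol} and \eqref{eq:dioph}.

\begin{theorem}\label{th:dense}
There are $m\in\mathbb N$ and $\delta\in(0,1)$, depending only on $d$ and $\kappa$, such that the following holds under the standing assumptions. For all sufficiently large $R$ and all $x,y\in\RR^d$ there are $g\in\cG(m,R)$ and $n\in\ZZ^d$ with
$$gx+n\in W^c(y),\qquad\abs{gx+n-y}\le R^{-\delta}.$$
In particular $\cG x+\ZZ^d$ is dense in $\RR^d$ for every $x$.
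\end{theorem}

\subsection{Regularity and existence of first integrals}

\begin{definition}
A \emph{first integral} is a continuous map $\varphi:\RR^d\to E^c$ such that $\varphi-\pi^c$ is periodic and $\varphi\circ g=\varphi$ for all $g\in\cG$.
\end{definition}

By Theorem \ref{th:dense}, any two first integrals differ by a constant.

\begin{proposition}\label{po:reg}
A first integral $\varphi$ is $C^1$ along center leaves. Its derivative along these leaves is continuous on $\RR^d$ and is invertible at every point.
\end{proposition}

\begin{proof}
Let $\ell$ be a linear form on $E^c$ and put $u=\ell\circ\varphi$. In the coordinate $z\in E^c$ on a center leaf, $u(z)-\ell(z)$ is bounded. Hence $u(z)-\abs z^2$ attains a maximum on that leaf, at some point $x_0$, and there the graph of $u$ is touched from above by a paraboloid.

The maps $x\mapsto gx+n$, with $g\in\cG(m,R)$ and $n\in\ZZ^d$, change $u$ only by constants. We use them to move this paraboloid. By Theorem \ref{th:dense} and Lemma \ref{le:hol}(b), every center leaf contains an $R^{-\delta}$-dense set $X_R$, increasing with $R$, such that for $y\in X_R$ and all $z$ in the leaf
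\begin{equation}\label{eq:touch}
u(z)\le u(y)+p_y(z-y)+M\abs{z-y}^2.
\end{equation}
Here $p_y$ is a linear form and $\abs{p_y}\le M=CR^{O(\ve)}$. In particular, $\abs{u(y)-u(y')}\le2M\abs{y-y'}$ for $y,y'\in X_R$ with $\abs{y-y'}\le1$.

Given $z$, choose $y_j\in X_{2^jR}$ with $\abs{y_j-z}\le(2^jR)^{-\delta}$, for $j\ge0$. Summing over $j$ and using the continuity of $u$, we get $\abs{u(y_0)-u(z)}\le CR^{O(\ve)-\delta}$. Now \eqref{eq:touch} with $y=y_0$, applied at $z+t$ and at $z-t$, gives
$$u(z+t)+u(z-t)-2u(z)\le CR^{O(\ve)}\bigl(R^{-\delta}+\abs t^2\bigr).$$
For small $t$ take $R=\abs t^{-2/\delta}$. The right side is then at most $C\abs t^{3/2}$. The same argument applies to $-u$.

A bounded continuous function whose second differences are $O(\abs t^{3/2})$ is of class $C^{1,1/2}$ \cite[Chapter V, \S4]{Ste}. So $\varphi$ is uniformly $C^{1,1/2}$ along center leaves. Since $\varphi$ is continuous in the coordinates $(H,\pi^c)$, its central derivative is continuous as well.

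The set where this derivative is singular is closed, periodic and $\cG$-invariant. By Theorem \ref{th:dense} it is empty or all of $\RR^d$. On a center leaf, $\varphi$ is at bounded distance from the identity of $E^c$, and so is onto. Sard's theorem excludes the second case.
\end{proof}

Let $\cN(V)=V\times\bigwedge^2V$ be the free two-step nilpotent Lie group on $V$, with product $(v,z)(v',z')=(v+v',z+z'+\frac12v\wedge v')$.

\begin{proposition}\label{po:exist}
Suppose that $\cN(V)$ acts continuously on $\RR^d$ in such a way that $(v,0)$ acts as $\tau_v$ for all $v\in E^s\cup E^u$. Then a first integral exists, and it is $C^{r-1}$ on $\RR^d$.
\end{proposition}

\begin{proof}
Let $B_N=\{(v,z):\abs v\le N,\ \abs z\le N^2\}$. The commutator of $(v,0)$ and $(w,0)$ is $(0,v\wedge w)$. So every element of $B_N$ acts as an element of $\cG(m_0,CN)$, where $m_0$ depends only on $d$. Using Lebesgue measure, which is Haar measure on $\cN(V)$, define
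$$\varphi_N(x)=\frac1{\abs{B_N}}\int_{B_N}\pi^c(\gamma x)\,d\gamma .$$
Then $\varphi_N-\pi^c$ is periodic. By Lemma \ref{le:hol}(b), the central derivatives of $\varphi_N$ of orders $1,\dots,r+1$ are at most $CN^{O(\ve)}$.

Let $w\in E^s\cup E^u$ with $\abs w\le N$. The translate $B_N\cdot(w,0)$ lies in $B_{2N}$, and differs from $B_N$ by a set of relative measure at most $C\abs w/N$. For $\gamma\in B_{2N}$ we have $\abs{\pi^c(\gamma x)-\pi^cx}\le CN^{O(\ve)}$, by Lemma \ref{le:hol}(a). Hence
\begin{equation}\label{eq:folner}
\abs{\varphi_N(\tau_wx)-\varphi_N(x)}\le C\abs w\,N^{-1+O(\ve)} .
\end{equation}

The function $\psi_N=\varphi_{2N}-\varphi_N$ is periodic. Apply Theorem \ref{th:dense} with $R=N^{1/2}$ to the points $0$ and $y$. Use \eqref{eq:folner} along the path, and the bound on the first derivative across the remaining central gap. This gives, for all $y$,
$$\abs{\psi_N(y)-\psi_N(0)}\le CN^{-1/2+O(\ve)}+CN^{-\delta/2+O(\ve)}\le CN^{-\delta/3}.$$
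Interpolate between this estimate and the bound on derivatives of order $r+1$. We find that the $C^r$ norm of $\psi_N-\psi_N(0)$ on each center leaf is at most
$$CN^{-\delta/(3r+3)+O(\ve)}.$$
The exponent is negative, since $\ve$ is small. Therefore $\varphi_{2^j}-\varphi_{2^j}(0)$ converges uniformly to a map $\varphi$, which is uniformly $C^r$ along center leaves. By \eqref{eq:folner}, $\varphi$ is a first integral.

Since $\varphi$ is constant along $W^u$, fact (F3) shows that it is uniformly $C^r$ along $W^{cu}$. It is also constant along $W^s$. Journ\'e's lemma \cite{J} says that a function which is uniformly $C^{j,\beta}$, $0<\beta<1$, along two complementary continuous foliations with uniformly $C^{j,\beta}$ leaves is of class $C^{j,\beta}$. Thus $\varphi$ is $C^{r-1}$.
\end{proof}

\section{Proof of Theorems \ref{th:1} and \ref{th:2}}\label{sec:proofs}

\subsection{Lyapunov holonomies of the perturbed action}\label{sec:lyap}
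Let $\rho$ and $\alpha$ be as in Theorem \ref{th:1}, and fix $r\ge2$. Choose non-zero exponents $\chi_1,\dots,\chi_p$ of $\rho$, one for each of the distinct hyperplanes $\ker\chi$. Let $V_i^+$ be the sum of the spaces $E_\chi$ with $\chi$ a positive multiple of $\chi_i$. Define $V_i^-$ in the same way with negative multiples. Put
$$V_i=V_i^+\oplus V_i^-,\qquad V=\bigoplus_iV_i,\qquad V_i'=\bigoplus_{j\ne i}V_j .$$

\begin{lemma}\label{le:rank}
Each $V_i'$ is Diophantine, and hence so is $V$.
\end{lemma}

\begin{proof}
The space $V_i'$ is spanned by algebraic vectors. The smallest rational subspace $L$ containing it is $\rho$-invariant. Suppose that $L\ne\RR^d$. Then $\rho$ acts on $\RR^d/L$ by integer matrices, and all exponents there are real multiples of $\chi_i$.

There are infinitely many $a\in\Sigma$ with $\abs{\chi_i(a)}\le1$. For these $a$ the eigenvalues of $\rho(a)$ on $\RR^d/L$ are bounded, so only finitely many characteristic polynomials occur. A joint eigenvalue therefore takes the same value at two distinct elements $a,a'\in\Sigma$. Then $\rho(a-a')$ has eigenvalue $1$, which is impossible. So $L=\RR^d$, and Lemma \ref{le:dioph} applies.
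\end{proof}

We apply Section \ref{sec:paths} to two finite families of elements, chosen in the following order.

First fix a finite set $\cA\subset\ZZ^k$ that meets every Weyl chamber and is disjoint from the walls. For $a\in\cA$, the matrix $\rho(a)$ has center $E_0$ and hyperbolic part $V$. It is $\ve$-neutral for every $\ve>0$, with constants $\lambda_a,\Lambda_a$ independent of $\ve$. Put $\theta=\min_{a\in\cA}1/\Lambda_a$.

Next fix $\ve<\theta/2$, small enough for Section \ref{sec:paths} to apply to $V$ and to all the $V_i'$, and small enough for \eqref{eq:eps} below.

For each $i$, take a point of $\ker\chi_i$ that lies on no other wall, and let $a_i\in\ZZ^k$ be a nearest integer point to a large multiple of it. Then $\rho(a_i)$ is $\ve$-neutral, with center $E_0\oplus V_i$ and hyperbolic part $V_i'$.

Finally take $\alpha$ so close to $\rho$ that the standing assumptions hold for $\alpha(b)$, for every $b\in\cA\cup\{a_1,\dots,a_p\}$. We mark the objects attached to $b$ by an index $b$.

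The lifts of the generators of $\alpha$ that are close to those of $\rho$ commute, because their commutators are small integer translations. So $\alpha$ lifts to an action $a\mapsto F_a$ on $\RR^d$, with $F_a-\rho(a)$ periodic. By \eqref{eq:equiv} and uniqueness, all $a\in\cA$ have the same Franks map $H:\RR^d\to V$, and $HF_a=\rho(a)H$ for all $a\in\ZZ^k$. The Franks map of $a_i$ is the $V_i'$-component of $H$.

\begin{lemma}\label{le:consistent}
Let $a\in\cA$ and $b\in\cA\cup\{a_1,\dots,a_p\}$. If $v\in E^s_a$ and $v\in E_b^s\cup E_b^u$, then $\tau^a_v=\tau^b_v$.
\end{lemma}

\begin{proof}
Suppose that $v\in E^s_b$; the other case is symmetric. By \eqref{eq:equiv} and Lemma \ref{le:hol}(c),
$$\abs{F_b^n\tau_v^ax-F_b^nx}=\abs{\tau^a_{\rho(b)^nv}F_b^nx-F_b^nx}\le Ce^{-\theta\lambda_bn}.$$
As $\theta>2\ve$, fact (F2) gives $\tau^a_vx\in W^s_b(x)$. Moreover $\tau_v^a$ shifts the Franks map of $b$ by $v$. These two properties define $\tau^b_v$.
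\end{proof}

Thus for $v\in V_i^\pm$ there is a well defined map $\tau_v$, equal to $\tau_v^a$ for every $a\in\cA$ that contracts $V_i^\pm$. Let $\cG_i$ be the group generated by the $\tau_v$ with $v\in V_i^+\cup V_i^-$.

If $i\ne j$, then for any choice of signs some $a\in\cA$ contracts both $V_i^\pm$ and $V_j^\pm$. Since $\tau^a$ is an action of the abelian group $E^s_a$, the groups $\cG_i$ and $\cG_j$ commute. By Lemma \ref{le:consistent}, the $su$-group of $a\in\cA$ is $\prod_j\cG_j$, and the $su$-group of $a_i$ is $\prod_{j\ne i}\cG_j$.

\subsection{Generators and relations}
We use the following theorem of Gleason and Palais \cite[Sections 3 and 7]{GP}. In a Hausdorff topological group, the path components of open sets form a base for a finer group topology. This topology is locally path connected and has the same paths. If the group admits a continuous injective map to a Euclidean space, then it is a Lie group in the finer topology.

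\begin{proposition}\label{po:nil}
Each $\cG_i$ is a connected Lie group, nilpotent of step at most two. It acts continuously on $\RR^d$, and $\tau_v=\exp\iota(v)$ for $v\in V_i^\pm$, where $\iota$ is a linear map from $V_i$ to its Lie algebra $\mathfrak g_i$.
\end{proposition}

\begin{proof}
Give $\cG_i$ the topology of uniform convergence, and write $\norm g=\sup_x\abs{gx-x}$. Then $\norm{gg'}\le\norm g+\norm{g'}$. By Lemma \ref{le:hol}(c), the group is path connected.

If $g\in\cG_i$ fixes a point $x$, then it fixes every point of $\bigl(\prod_{j\ne i}\cG_j\bigr)x+\ZZ^d$. This set is dense, by Theorem \ref{th:dense} applied to $a_i$, so $g=\id$. Hence the orbit map $g\mapsto g(0)$ is continuous and injective. In the finer topology, $\cG_i$ is therefore a connected Lie group of dimension at most $d$.

The homomorphisms $v\mapsto\tau_v$ on $V_i^\pm$ remain continuous, and so do the automorphisms $g\mapsto F_agF_a^{-1}$. This gives the linear map $\iota$, whose image generates $\mathfrak g_i$. It also gives automorphisms $a_*$ of $\mathfrak g_i$ with $a_*\iota(v)=\iota(\rho(a)v)$.

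By the ball--box construction \cite[Chapter 2]{M}, for small $X\in\mathfrak g_i$ the element $\exp X$ is a product of a bounded number of maps $\tau_v$ with $\abs v\le C\abs X^{1/d}$. Lemma \ref{le:hol}(c) gives
\begin{equation}\label{eq:ballbox}
\norm{\exp X}\le C\abs X^{\theta/d}.
\end{equation}

Let $X$ be a bracket of two or three elements $\iota(v_l)$, where each $v_l$ lies in a Lyapunov space contained in $V_i$. Let $\chi$ be the sum of the exponents of the $v_l$. We claim that $X=0$ if $\chi\ne0$.

Choose $a\in\cA$ with $\chi(a)<0$. Only finitely many pairs $(\chi,a)$ can occur, and they depend only on $\rho$ and $\cA$. So we may assume that $\ve$ was chosen with
\begin{equation}\label{eq:eps}
\ve\lambda_a<\theta\abs{\chi(a)}/2d
\end{equation}
for all of them. Every $g\in\cG_i$ shifts $H$ by a constant, and this constant defines a continuous homomorphism $\cG_i\to V_i$. It vanishes on $g=\exp tX$, because $X$ is a bracket. Hence $gx\in W^c_a(x)$ for every $x$.

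We have $\abs{a_*^nX}\le Ce^{n\chi(a)/2}$. So (F2) and \eqref{eq:ballbox} give, for large $n$,
$$C^{-1}e^{-\ve\lambda_an}\abs{gx-x}\le\abs{F_a^ngx-F_a^nx}\le\norm{\exp(ta_*^nX)}\le Ce^{n\theta\chi(a)/2d}.$$
By \eqref{eq:eps}, $gx=x$. This holds for all $t$ and $x$, and the claim follows.

Now consider $[[\iota(v_1),\iota(v_2)],\iota(v_3)]$. If the exponents of $v_1$ and $v_2$ have non-zero sum, the inner bracket vanishes. Otherwise the total exponent is that of $v_3$, which is non-zero, and the whole bracket vanishes. Thus $\mathfrak g_i$ has step at most two.
\end{proof}

\subsection{Proof of Theorem \ref{th:1}}
By Proposition \ref{po:nil}, the linear map $\iota:V\to\bigoplus\mathfrak g_i$ integrates to a homomorphism $\cN(V)\to\cG_1\times\dots\times\cG_p$. As the $\cG_i$ commute, we obtain a continuous action of $\cN(V)$ on $\RR^d$. By Lemma \ref{le:consistent}, it satisfies the hypothesis of Proposition \ref{po:exist} for each $a\in\cA$. Its restriction to $\cN(V_i')$ satisfies that hypothesis for $a_i$.

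Let $\varphi:\RR^d\to E_0$ be a first integral for an element of $\cA$. For any $a\in\ZZ^k$, the map $\rho(a)^{-1}\varphi F_a$ is also a first integral, by \eqref{eq:equiv}. Hence $\varphi F_a=\rho(a)\varphi+c(a)$ for some constant $c(a)$. Fix $a'\in\Sigma\setminus\{0\}$. Since $\rho(a')-1$ is invertible, we can add a constant to $\varphi$ so that $c(a')=0$. Commutativity then gives $(\rho(a')-1)c(a)=0$, so $c(a)=0$ for all $a$.

Put $h=H+\varphi$. Then $h-\id$ is periodic, and
$$hF_a=\rho(a)h,\qquad h\tau_v=h+v\quad(v\in V_i^\pm).$$

Let $h_i$ be the component of $h$ in $E_0\oplus V_i$. It is invariant under $\prod_{j\ne i}\cG_j$, so it is a first integral for $a_i$. By Proposition \ref{po:exist} and uniqueness of first integrals, $h_i$ is $C^{r-1}$. This holds for every $i$, so $h$ is $C^{r-1}$.

By Proposition \ref{po:reg}, the kernel of $Dh_i$ at $x$ is exactly $T_xW^s_{a_i}\oplus T_xW^u_{a_i}$. This space is uniformly close to $V_i'$ when $\alpha$ is close to $\rho$. Since $\bigcap_iV'_i=0$, the kernels have trivial intersection, and $Dh$ is invertible everywhere. So $h$ induces a covering of $\TT^d$ of degree one, that is, a diffeomorphism.

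We have shown that for each $r\ge2$ there is a $C^1$ neighborhood $\mathcal V_r$ of $\rho$ in which every $C^\infty$ action is $C^{r-1}$ conjugate to $\rho$. It remains to see that $\mathcal V_2$ works for all $r$.

Let $\alpha\in\mathcal V_2$, and let $h$ be a $C^1$ conjugacy. Given $r$, choose a $C^\infty$ diffeomorphism $g$ so $C^1$-close to $h$ that $g\alpha g^{-1}\in\mathcal V_r$. Let $h'$ be a $C^{r-1}$ conjugacy from $g\alpha g^{-1}$ to $\rho$. Then $h'gh^{-1}$ commutes with $\rho$. A homeomorphism of $\TT^d$ that commutes with an ergodic automorphism is affine \cite{AP}. Hence $h$ is $C^{r-1}$. As $r$ is arbitrary, $h$ is $C^\infty$. \qed

\subsection{Proof of Theorem \ref{th:2}}\label{sec:th2}
Split $\RR^d$ according to the eigenvalues of $A$ of modulus less than, equal to and greater than one. Then $A$ is $\ve$-neutral for every $\ve>0$. On the quotient by the smallest rational subspace containing $V=E^s\oplus E^u$, all eigenvalues of $A$ have modulus one. By Kronecker's theorem they are roots of unity, so this quotient is trivial. By Lemma \ref{le:dioph}, $V$ is Diophantine.

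Choose $\mathcal U$ so that the standing assumptions hold with $r=2$, and so that $F-\id$ is a diffeomorphism of $\RR^d$. This is possible because $A-1$ is invertible. Then $F$ has a fixed point $x_0$, and $f$ has only finitely many fixed points.

Let $f=\alpha(a_0)\in\mathcal U$, and let $\rho$ be the linear part of $\alpha$. The stabilizer in $\ZZ^k$ of the image of $x_0$ in $\TT^d$ has finite index. It contains $a_0$ and an element $b$ for which $B=\rho(b)$ is hyperbolic. The lift $F_b$ of $\alpha(b)$ that fixes $x_0$ commutes with $F$.

Apply the formulas of Section \ref{sec:hol} to $F_b$ and $B$. They require only that $F_b-B$ be periodic, and they give a unique continuous $h:\RR^d\to\RR^d$ with $h-\id$ periodic and $hF_b=Bh$. The increments of the defining sequences decay exponentially, and their Lipschitz constants grow at most exponentially. So $h$ is H\"older continuous. By uniqueness, $hF=Ah$.

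Put $\varphi=\pi^ch$. If $y\in W^s(x)$, then
$$\abs{\varphi(x)-\varphi(y)}\le\norm{A^{-n}|_{E^c}}\,\abs{\varphi(F^nx)-\varphi(F^ny)}\longrightarrow0,$$
since the first factor grows at most polynomially and the second decays exponentially. The same holds along $W^u$. Thus $\varphi$ is a first integral.

By Proposition \ref{po:reg}, the central derivative of $\varphi$ is a continuous trivialization of $TW^c$. In this trivialization, the derivative of $\alpha(b+na_0)$ on $TW^c$ is the constant matrix $BA^n|_{E^c}$. Its eigenvalues have the same moduli as those of $B|_{E^c}$, so it is hyperbolic. For large $n$, the map $\alpha(b+na_0)$ also contracts $TW^s$ and expands $TW^u$ uniformly. So it is an Anosov diffeomorphism.

The theorem of Rodriguez Hertz and Wang \cite{RHW} states that a $C^\infty$ action of $\ZZ^k$ on a torus is $C^\infty$ conjugate to an affine action if it has an Anosov element and its linear part has no rank one factor. This completes the proof. \qed

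\subsection{Proof of Corollary \ref{cor:1}}
Let $f\in\mathcal U$, and let $x_0$ be as above. The stabilizer $Z_0$ in $Z^\infty(f)$ of the image of $x_0$ has finite index. Elements of $Z_0$ have lifts that fix $x_0$ and commute with $F$. If such a lift has trivial linear part, it commutes with $\ZZ^d$, and by \eqref{eq:equiv} it commutes with $\cG$. It then fixes the dense set $\cG x_0+\ZZ^d$ pointwise, and so is the identity. Thus $Z_0$ embeds in $Z(A)$, which proves the first assertion.

The matrix $A$ has eigenvalues inside, on and outside the unit circle, so $r_1+r_2-1\ge2$. Suppose that $\ell=r_1+r_2-1$. Choose a subgroup $\ZZ^\ell\subset Z_0$ that contains $f$. Its linear part has finite index in $Z(A)$. Units of infinite order are ergodic, so this linear part is of higher rank. By Dirichlet's unit theorem it contains a hyperbolic matrix. By Theorem \ref{th:2}, $f$ is smoothly conjugate to an affine map with linear part $A$, and hence to $A$. The converse is clear. \qed

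\section{Koszul complexes and density of paths}\label{sec:koszul}

In this part we prove Theorem \ref{th:dense}. The idea is as follows. Holonomies carry every cycle in a thin neighborhood of an accessibility class into one small ball, where there is little room for homology. So the lattice translates of a cycle satisfy a linear relation. Such relations suffice to build, one skeleton at a time, a $d$-chain that covers the torus.

\subsection{A covering criterion}
All chains and homology groups are singular, with rational coefficients.

\begin{proposition}\label{po:koszul}
For each $d$ there is an integer $J$ with the following property. Let $n_1,\dots,n_d$ be a basis of a lattice $L\subset\RR^d$, and let $N\ge1$ be an integer. Let $Y_0\subset Y_1\subset\dots\subset Y_J$ be non-empty subsets of $\RR^d$ such that, for $j<J$,
\begin{itemize}
\item[(1)] $Y_j+ln_i\subset Y_{j+1}$ for $1\le i\le d$ and $l=0,\dots,N$;
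\item[(2)] the map $H_q(Y_j)\to H_q(Y_{j+1})$ has rank at most $N$ for all $q$.
\end{itemize}
Then $Y_J+L$ is dense in $\RR^d$.
\end{proposition}

\begin{proof}
The ring $\mathcal R=\QQ[t_1^{\pm1},\dots,t_d^{\pm1}]$ acts on chains in $\RR^d$, with $t_i$ acting as translation by $n_i$. By (1), a polynomial of degree at most $MN$ in each variable takes chains in $Y_j$ to chains in $Y_{j+dM}$. Fix $x\in Y_0$. For $i\in I\subset\{1,\dots,d\}$ put $\sigma(i,I)=(-1)^{\#\{i'\in I:\,i'<i\}}$.

A \emph{system of height $q$} consists of non-zero polynomials $P_i\in\QQ[t_i]$, $1\le i\le d$, and $\abs I$-chains $c_I$, $\abs I\le q$, such that $c_\emptyset=[x]$ and
\begin{equation}\label{eq:koszul}
\partial c_I=\sum_{i\in I}\sigma(i,I)\,P_i\,c_{I\setminus i}.
\end{equation}
In other words, it is a chain map defined on the $q$-skeleton of the Koszul complex of $P_1,\dots,P_d$.

\smallskip
\emph{Step 1. For each $q\le d$ there is a system of height $q$ with $\deg P_i\le M_qN$ and with all chains in $Y_{j_q}$, where $M_q$ and $j_q$ depend only on $q$ and $d$.}

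For $q=0$ take $P_i=1$. Suppose we have such a system of height $q<d$. For $\abs I=q+1$, let $z_I$ be the right side of \eqref{eq:koszul}. It is a $q$-cycle, since the terms of its boundary cancel in pairs. It lies in $Y_j$, where $j=j_q+dM_q$.

Let $i=\min I$. The $N+1$ cycles $t_i^lz_I$, $0\le l\le N$, lie in $Y_{j+1}$. By (2), their classes in $Y_{j+2}$ are linearly dependent. So there are a non-zero $S_I\in\QQ[t_i]$ of degree at most $N$ and a chain $b_I$ in $Y_{j+2}$ with $S_Iz_I=\partial b_I$.

Let $Q_i\in\QQ[t_i]$ be the product of the $S_I$ over all $I$ with $\abs I=q+1$ and $\min I=i$. Replace $P_i$ by $Q_iP_i$, and replace $c_K$ by $\bigl(\prod_{i\in K}Q_i\bigr)c_K$ for $\abs K\le q$. This preserves \eqref{eq:koszul}. It multiplies $z_I$ by $\prod_{i\in I}Q_i$, which is divisible by $S_I$. Hence the chains
$$c_I=\Bigl(S_I^{-1}\prod_{i\in I}Q_i\Bigr)b_I$$
extend the system to height $q+1$. Since $\deg Q_i\le2^dN$, the required bounds hold. We put $J=j_d$.

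\smallskip
\emph{Step 2. The translates by $L$ of the top chain of a system of height $d$ have dense union.}

The coefficients of $\partial c_{\{i\}}=P_i[x]$ sum to zero, so $P_i=(t_i-1)\widehat P_i$ for a polynomial $\widehat P_i$. Let $e_I$ be the oriented parallelepiped $x+\sum_{i\in I}[0,1]n_i$ with its standard triangulation. Then
$$\partial e_I=\sum_{i\in I}\sigma(i,I)(t_i-1)e_{I\setminus i}.$$
The chains $u_I=c_I-\bigl(\prod_{i\in I}\widehat P_i\bigr)e_I$ therefore satisfy \eqref{eq:koszul}, with $u_\emptyset=0$.

There are $(\abs I+1)$-chains $w_I$ in $\RR^d$ such that $w_\emptyset=0$ and
\begin{equation}\label{eq:homotopy}
u_I=\partial w_I+\sum_{i\in I}\sigma(i,I)P_i\,w_{I\setminus i}.
\end{equation}
Indeed, suppose that \eqref{eq:homotopy} holds for the proper subsets of $I$. Then $u_I-\sum\sigma(i,I)P_iw_{I\setminus i}$ is a cycle of positive degree in $\RR^d$, and hence a boundary.

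Now let $I=\{1,\dots,d\}$, and suppose that $Y_J+L$ is not dense. Then there is a point $y\notin Y_J+L$ in the interior of the parallelepiped $e_I$. Choose a $d$-cocycle $\omega$ that vanishes on simplices missing $y$ and represents a generator of $H^d(\RR^d,\RR^d\setminus\{y\})$, normalized by $\omega(e_I)=1$. For a $d$-chain $c$ put
$$\mu(c)=\sum_{l\in\ZZ^d}\omega(t^{-l}c)\,t^l\in\mathcal R .$$
The sum is finite. The map $\mu$ is $\mathcal R$-linear and vanishes on boundaries. We have $\mu(e_I)=1$. We also have $\mu(c_I)=0$, because $c_I$ misses $y+L$. Applying $\mu$ to \eqref{eq:homotopy}, we obtain
$$\widehat P_1\cdots\widehat P_d\in(P_1,\dots,P_d).$$

But $\mathcal R/(P_1,\dots,P_d)$ is the tensor product over $\QQ$ of the algebras $\QQ[t_i^{\pm1}]/(P_i)$. The class of $\widehat P_i$ in the $i$-th algebra is non-zero, because $t_i-1$ is not a unit of $\QQ[t_i^{\pm1}]$. So the product of these classes is non-zero. This is a contradiction.
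\end{proof}

\subsection{Proof of Theorem \ref{th:dense}}
We may assume that $x$ lies in a fixed bounded fundamental domain of $\ZZ^d$. Let $J$ be given by Proposition \ref{po:koszul}, and put
$$\delta=\frac1{8d(\kappa+1)},\qquad N=\lceil R^{3d\delta}\rceil,\qquad T=R^{1/2},\qquad\eta=R^{-2\delta}.$$
Throughout, $R$ is large and $j\le3J$.

By Lemma \ref{le:hol}, there is a number $D$ with $R^\ve\le D\le R^{O(\ve)}$ such that, for $v\in E^s\cup E^u$ with $\abs v\le R$,
\begin{gather}
\abs{\tau_vy-y-v}\le D,\label{eq:drift}\\
\dist\bigl(\tau_vy,\ \cG(3,R)y'\bigr)\le D\abs{y-y'}\quad\text{if }\abs{y-y'}\le1.\label{eq:spread}
\end{gather}
To get \eqref{eq:spread}, first move $y'$ into $W^c(y)$ by part (d) of the lemma, and then apply part (b). Since $\ve$ is small, we have $D\le T$ and $D^{3J+1}\le R^\delta$.

Let $U_j$ be the open $D^j\eta$-neighborhood of $\cG(3j,R)x+\ZZ^d$. These sets are periodic and increasing. By \eqref{eq:spread}, $\tau_vU_j\subset U_{j+1}$ for $\abs v\le R$. Define
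$$X_j=\{y\in U_j:\ \abs{\pi_Vy}\le(j+1)T,\ \abs{\pi^cy}\le(j+1)D\}.$$
Then $x\in X_0$. We check the hypotheses of Proposition \ref{po:koszul} for $Y_j=X_{3j}$.

Choose $n_1,\dots,n_d$ as in \eqref{eq:dioph}. For $0\le l\le N$ we have
$$\abs{ln_i}\le CN^{\kappa+1}\le CR^{3/8}\le T,\qquad\abs{\pi^c(ln_i)}\le C\le D.$$
Hence $X_j+ln_i\subset X_{j+1}$, which gives (1).

For $y\in X_j$ and $0\le t\le1$ put
$$\Psi_t(y)=\tau_{-t\pi^sy}\,\tau_{-t\pi^uy}\,y .$$
This is a homotopy with $\Psi_0=\id$, and both legs have parameter at most $(j+1)T\le R$. By \eqref{eq:drift}, $\Psi_t(y)$ is within $2D$ of $y-t\pi_Vy$. So the homotopy takes place in $X_{j+2}$, and $\Psi_1(X_j)$ lies in the ball of radius $(j+3)D$ about the origin.

Subdivide $\RR^d$ into a grid of closed cubes of diameter $\eta$. Let $Z$ be the union of the cubes that meet $\Psi_1(X_j)$. Then $Z\subset X_{j+3}$, and $Z$ is a cubical complex with at most
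$$C(D/\eta)^d\le CR^{2d\delta+O(\ve)}\le N$$
cells. The inclusion $X_j\to X_{j+3}$ is homotopic to a map that factors through $Z$. It therefore has rank at most $N$ in homology, which gives (2).

By Proposition \ref{po:koszul}, $U_{3J}$ is dense. So every $y\in\RR^d$ is within $2D^{3J}\eta$ of a point of $\cG(9J,R)x+\ZZ^d$. By Lemma \ref{le:hol}(d), two more legs bring this point into $W^c(y)$, at distance at most $CD^{3J}\eta\le R^{-\delta}$ from $y$. This proves the theorem with $m=9J+2$. \qed

\end{document}
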